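\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\alg}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hh}{\hat{h}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{A uniform independence theorem for CM points}
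\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G18, 11G50, 14K15}

\begin{abstract}
Let $V \subset Y(1) \times A$ be a correspondence between the modular curve and an abelian variety, defined over a number field of degree $d$.
We prove that the images in $A$ of $n$ CM points are linearly independent, provided that their discriminants are at least $C d^{2+\epsilon}$ in absolute value and that no two of them are related by an isogeny of degree at most $C$.
The constant $C$ depends only on $n$, $\epsilon$ and the degree of $V$.
This removes the dependence on the heights of $A$ and $V$ from the independence theorem of Pila and Tsimerman.
The exponent $2$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Identify the modular curve $Y(1)$ with $\A^1$ through the $j$-invariant, so that its CM points are the \textit{singular moduli}.
Let $A$ be an abelian variety over a number field $k$.
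A \textit{correspondence} over $k$ is a closed, geometrically irreducible curve $V \subset Y(1) \times A$, defined over $k$, on which neither projection is constant.
It has \textit{degree at most} $\delta$ if $V \to Y(1)$ has degree at most $\delta$ and some ample line bundle on $A$ has degree at most $\delta$ on the smooth projective model of $V$.

A correspondence carries singular moduli to algebraic points of $A$.
When it comes from a modular parametrisation of an elliptic curve, these points include the Heegner points.
One expects them to satisfy no linear relations, apart from those caused by small discriminants or by isogenies of small degree.
Write $\Phi_N$ for the $N$th modular polynomial, and say that $x, y \in \C$ are $c$-\textit{linked} if $\Phi_N(x,y) = 0$ for some $1 \leq N \leq c$.
For a fixed correspondence with an elliptic curve, the expectation is a theorem of Pila and Tsimerman.

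\begin{thm}[{\cite[\S1]{PT22}}]\label{thm:PT}
Let $E$ be an elliptic curve, $V \subset Y(1) \times E$ a correspondence, and $n \in \Z_{>0}$.
There is a constant $C = C(E,V,n)$ with the following property.
Let $(x_1,P_1), \ldots, (x_n,P_n) \in V(\alg)$, where $x_i$ is a singular modulus of discriminant $\Delta_i$.
If every $\lvert \Delta_i \rvert > C$ and no two of the $x_i$ are $C$-linked, then $P_1, \ldots, P_n$ are linearly independent.
\end{thm}

The proof is by point counting.
It needs a bound for the coefficients of a hypothetical relation, and such bounds involve the heights of $E$ and $V$.
In the Andr\'e--Oort theorem for $Y(1)^n$, on the other hand, the discriminant bounds depend only on degrees \cite[Theorem~13.2]{Pil11}.
The problem considered here is whether the same is true of Theorem~\ref{thm:PT}.
Uniform Andr\'e--Oort does not answer this, because the locus where $\sum \alpha_i P_i = 0$ has a degree which grows with the $\alpha_i$.

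\subsection{Main results}

We show that the answer is yes.
Our result holds for abelian varieties of any dimension, and it determines the dependence on the field of definition.

\begin{thm}\label{thm:main}
Let $n, \delta \in \Z_{>0}$ and $\epsilon > 0$.
There is a constant $C = C(n,\delta,\epsilon)$ with the following property.
Let $A$ be an abelian variety over a number field $k$ of degree $d$, and let $V \subset Y(1) \times A$ be a correspondence over $k$ of degree at most $\delta$.
Let $(x_1,P_1), \ldots, (x_n,P_n) \in V(\alg)$, where $x_i$ is a singular modulus of discriminant $\Delta_i$.
Suppose that no two of the $x_i$ are $C$-linked and that
\[ \min_{1 \leq i \leq n} \lvert \Delta_i \rvert \geq C d^{2+\epsilon}. \]
Then $\alpha_1 P_1 + \ldots + \alpha_n P_n \notin A(k)$ for every non-zero $\alpha \in \Z^n$.
In particular, $P_1, \ldots, P_n$ are linearly independent over $\Z$.
\end{thm}

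The exponent $2+\epsilon$ cannot be replaced by $2-\epsilon$.
To see this, fix $V$ over $\Q$ and take $(x,P) \in V(\alg)$ with $x$ a singular modulus of discriminant $\Delta$.
The translate of $V$ by $-P$ contains $(x,0)$, and it is defined over a field of degree $O(\lvert \Delta \rvert^{1/2} \log \lvert \Delta \rvert)$.
The condition on isogenies is also needed, as the Hecke relations for a modular parametrisation show.

For elliptic curves, we can allow coefficients in the geometric endomorphism ring.

\begin{thm}\label{thm:end}
Let $n, \delta, d \in \Z_{>0}$.
There is a constant $C = C(n,\delta,d)$ with the following property.
Let $E$ be an elliptic curve over a number field $k$ of degree at most $d$, and let $V \subset Y(1) \times E$ be a correspondence over $k$ of degree at most $\delta$.
Let $(x_1,P_1), \ldots, (x_n,P_n) \in V(\alg)$, where $x_i$ is a singular modulus of discriminant $\Delta_i$.
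If every $\lvert \Delta_i \rvert \geq C$ and no two of the $x_i$ are $C$-linked, then $\alpha_1 P_1 + \ldots + \alpha_n P_n \notin E(k)$ for every non-zero $\alpha \in \End(E_{\alg})^n$.
\end{thm}

Taking for $V$ the graph of the abscissa, which has degree at most $2$, gives a concrete special case.

\begin{cor}
For every $n$ there is a constant $C(n)$ with the following property.
Let $x_1, \ldots, x_n$ be singular moduli, no two of them $C(n)$-linked, whose discriminants are at least $C(n)$ in absolute value.
Then, for every separable cubic $f \in \Q[X]$, the points $(x_i, \sqrt{f(x_i)})$ are linearly independent on the elliptic curve $y^2 = f(x)$.
\end{cor}

These results have three limitations.
We do not make the constants effective.
All $n$ points must lie on the same correspondence.
Finally, a bound on $\delta$ leaves only finitely many modular parametrisations, so we obtain no uniformity in the conductor for classical Heegner points.

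\subsection{Previous results on the independence of CM points}

Nekov\'a\v{r} and Schappacher \cite{NS99} proved that only finitely many Heegner points on a given elliptic curve are torsion.
The main later results are as follows.
\begin{enumerate}
\item Rosen and Silverman \cite{RS07} proved the independence of Heegner points attached to distinct imaginary quadratic fields whose class numbers have large odd part. K\"uhne \cite{Kuh21} strengthened this by class field theory, again for distinct fields.
\item Buium and Poonen \cite{BP09} showed that a correspondence with an elliptic curve sends only finitely many CM points into a given subgroup of finite rank. Baldi \cite{Bal20} treated isogeny classes.
\item Pila and Tsimerman \cite{PT22} described all the dependencies among $n$ points, with no restriction on the CM fields. They also allow Shimura curves in place of $Y(1)$.
\end{enumerate}
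In these statements the correspondence is fixed.
To our knowledge, no form of Theorem~\ref{thm:PT} that is uniform in $E$ and $V$ was known.

We first prove a bound which depends on the height of $V$, and then show that a relation forces this height to be controlled by the heights of the singular moduli.
Fowler \cite[\S\S3--4]{Fow26} uses this two-step technique for the equations $\sum a_i x_i^m = b$, where the second step is Cramer's rule applied to Galois conjugates.
Here the unknown $V$ enters non-linearly, and the relation has unbounded coefficients.
Our second step is therefore a height inequality on a fibre power of the universal correspondence, of the type introduced by Dimitrov, Gao and Habegger \cite{DGH21} and developed by Yuan and Zhang \cite{YZ}.
We make it uniform in the coefficients by the compactness argument of Habegger \cite{Hab09}, which Ge \cite{Ge24} has carried over to abelian schemes.
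The first step follows the Pila--Zannier strategy \cite{PZ08}, as \cite{PT22} does.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects the results that we quote and arranges the correspondences of bounded degree into finitely many families.
The height-dependent bound is proved in Section~\ref{sec:nonunif}.
In Section~\ref{sec:unif} we bound the height of $V$ and deduce Theorems~\ref{thm:main} and \ref{thm:end}.

\section{Preliminaries}\label{sec:prelim}

All number fields are subfields of $\C$, and $h$ denotes the absolute logarithmic Weil height.

\subsection{Singular moduli}\label{subsec:sing}

Let $\F \subset \HH$ be the standard fundamental domain for $\mathrm{SL}_2(\Z)$.
A singular modulus $x$ of discriminant $\Delta$ is an algebraic integer whose degree is the class number $\cl(\Delta) \leq \lvert \Delta \rvert$.
We have $x = j(\tau)$ for a point $\tau \in \F$ whose real and imaginary parts have degree at most $2$ and multiplicative height $O(\lvert \Delta \rvert)$.
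Every conjugate of $x$ has absolute value $O(\exp(\pi \lvert \Delta \rvert^{1/2}))$, and so
\begin{equation}\label{eq:htsing}
h(x) \ll \lvert \Delta \rvert^{1/2}.
\end{equation}
Siegel's theorem \cite{Sie35} and the class number formula for orders give, for every $\eta > 0$,
\begin{equation}\label{eq:siegel}
\cl(\Delta) \gg_\eta \lvert \Delta \rvert^{1/2-\eta}.
\end{equation}

On a proper special subvariety of $Y(1)^r$, either some coordinate is constant or two coordinates satisfy a modular equation.
Pila's Andr\'e--Oort theorem therefore has the following consequence.

\begin{prop}[{\cite[Theorem~1.1]{Pil11}}]\label{prop:AO}
Let $G \in \C[X_1, \ldots, X_r]$ be non-zero.
There is a constant $c$ such that $G(x_1, \ldots, x_r) \neq 0$ whenever the $x_i$ are singular moduli, no two of them $c$-linked, whose discriminants exceed $c$ in absolute value.
\end{prop}

We also need Pila's Ax--Lindemann theorem with derivatives.

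\begin{prop}[{\cite[Theorem~1.1]{Pil13}}]\label{prop:AL}
Let $\tau_1(t), \ldots, \tau_r(t)$ be non-constant algebraic functions which are holomorphic on a disc and take values in $\HH$.
Suppose that there is no relation $\tau_i = \gamma \tau_{i'}$ with $i \neq i'$ and $\gamma \in \mathrm{GL}_2^+(\Q)$.
Then the $2r$ functions $j(\tau_i)$, $j'(\tau_i)$ are algebraically independent over $\C(t)$.
\end{prop}

\subsection{Families of correspondences}

\begin{definition}\label{def:family}
A \textit{family} over a number field $K$ consists of a smooth, geometrically irreducible, locally closed subvariety $S$ of a projective space, a principally polarised abelian scheme $\cA \to S$ of relative dimension $g \geq 1$ with level $3$ structure, a closed subvariety $\cV \subset \A^1 \times \cA$ which is flat over $S$, and a ring $R \subset \C$.
We write $A_s$ and $V_s$ for the fibres at $s \in S(\C)$, and require the following.
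\begin{enumerate}
\item Each $V_s$ is an integral curve, finite over $\A^1$, which contains $(0,0)$ and whose projection generates $A_s$.
\item Each isomorphism class of pairs $(A_s, V_s)$, with $A_s$ polarised, occurs for only finitely many $s$.
\item Either $R = \Z$, or $\cA = E \times S$ for a CM elliptic curve $E$ whose endomorphisms are all defined over $K$, and $R = \End(E)$.
\end{enumerate}
\end{definition}

In both cases of (3), an element of $R$ acts on $\Lie A_s$ as a complex scalar.
Let $k \supset K$ be a number field and $s \in S(k)$.
We call $P_1, \ldots, P_n \in A_s(\alg)$ \textit{dependent modulo} $A_s(k)$ if $\sum \alpha_i P_i \in A_s(k)$ for some non-zero $\alpha \in R^n$.
We put $\lVert \alpha \rVert = \max_i \lvert \alpha_i \rvert$.

By (1), the Jacobian of the smooth projective model of $V_s$ surjects onto $A_s$.
Hence no non-zero invariant $1$-form on $A_s$ pulls back to zero on $V_s$.

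\begin{lem}\label{lem:reduce}
Let $\delta \in \Z_{>0}$.
There are finitely many families with $R = \Z$, over some number field $K$, with the following property.
Let $V \subset Y(1) \times A$ be a correspondence over $k$ of degree at most $\delta$.
Then there are a field $k' \supset kK$ with $[k' : k] \ll_\delta 1$, a point $s \in S(k')$ in one of the families, and a map $V(\alg) \to V_s(\alg)$ of the form $(x,P) \mapsto (x,P')$ such that, for all points $(x_i,P_i)$ and all $\alpha_i \in R$,
\[ \sum \alpha_i P_i \in A(k) \quad \mbox{implies} \quad \sum \alpha_i P_i' \in A_s(k'). \]
If $A$ is restricted to be isomorphic over $\alg$ to a fixed CM elliptic curve $E$, then the same holds with $R = \End(E)$, the families and the implied constant now depending also on $E$.
\end{lem}

\begin{proof}
The map $V \to \A^1$ is proper and non-constant, hence finite and surjective.
Choose $(0,P_0) \in V(\alg)$, so that $[k(P_0) : k] \leq \delta$, and translate $V$ by $-P_0$.
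The projection of the translate generates an abelian subvariety $B \subset A$ of some dimension $g \geq 1$.
Let $L$ be an ample line bundle as in the definition of the degree, and let $\chi = h^0(B, L)$.
A curve which generates $B$ has $L$-degree at least $g \chi^{1/g}$, by \cite[Proposition~4.1]{Deb94}.
Thus $g \leq \delta$ and $\chi \leq \delta^\delta$.

Over an extension of bounded degree, the polarisation of $B$ descends along an isogeny $\phi \colon B \to B'$ of degree $\chi$ to a principal polarisation, and $B'$ acquires a level $3$ structure.
Put $P' = \phi(P - P_0)$.
The image $V'$ of $V$ has degree at most $\delta$ and satisfies condition (1) of Definition~\ref{def:family}.

Let $\mathfrak{A}$ be the universal abelian scheme over the fine moduli space of principally polarised abelian varieties of dimension $g$ with level $3$ structure.
Integral curves of bounded degree have only finitely many Hilbert polynomials.
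So the closures of the curves $V'$ are parametrised by a subscheme of finite type of the relative Hilbert scheme of $\PP^1 \times \mathfrak{A}$.
Condition (1) defines a constructible subset of it.
Partition this subset, over a suitable $K$, into finitely many smooth, geometrically irreducible, locally closed pieces $S$.
Condition (2) holds because a polarised abelian variety has finitely many automorphisms and level $3$ structures.

In the CM case, identify $A$ with $E$ over an extension of bounded degree, put $P' = P - P_0$, and use the Hilbert scheme of $\PP^1 \times E$.
\end{proof}

\subsection{Heights}

Fix a family, and a symmetric, rigidified, relatively ample line bundle $L$ on $\cA$ which induces twice the principal polarisation.
Let $\hh$ be the associated N\'eron--Tate height on the fibres, and let $h_{\mathrm{F}}$ be the stable Faltings height.
For $s \in S(\alg)$ and $(x,P) \in V_s(\alg)$, we have
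\begin{equation}\label{eq:upper}
h_{\mathrm{F}}(A_s) \ll 1 + h(s), \qquad \hh(P) \ll 1 + h(s) + h(x).
\end{equation}
The first estimate is the comparison of $h_{\mathrm{F}}$ with a height on the moduli space \cite[\S3]{Fal83}.
For the second, $\hh$ differs from a Weil height on $\cA$ by $O(1 + h(s))$, by the Silverman--Tate theorem \cite[Theorem~A.1]{DGH21}.
Since $\cV \to S \times \A^1$ is finite, that Weil height is $O(1 + h(s) + h(x))$ on $\cV$, by \cite{Sil11} and Noetherian induction.

\begin{prop}\label{prop:masser}
For each $r \in \Z_{>0}$ there is a constant $c$, depending only on $r$ and the family, with the following property.
Let $F \supset K$ be a number field, $s \in S(F)$, and $q \geq 1$.
If $Q_1, \ldots, Q_r \in A_s(F)$ are linearly dependent over $\Z$ and satisfy $\hh(Q_i) \leq q$, then they satisfy a non-trivial relation whose coefficients are at most
$c \, \bigl( q \, [F : \Q] \, (1 + h(s)) \bigr)^c$
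in absolute value.
\end{prop}

\begin{proof}
Let $w = \# A_s(F)_{\mathrm{tors}}$, and let $\eta \in (0,1]$ be a lower bound for $\hh$ on the non-torsion points of $A_s(F)$.
By Masser \cite[Theorem~A]{Mas88}, the group of relations is generated by vectors with entries at most $r^{r-1} w (q/\eta)^{(r-1)/2}$ in absolute value.
By Gaudron and R\'emond \cite{GR25}, both $w$ and $1/\eta$ can be bounded by a polynomial in $[F : \Q] \max\{1, h_{\mathrm{F}}(A_s)\}$ which depends only on $g$ and the degree of the polarisation.
Now apply \eqref{eq:upper}.
\end{proof}

\subsection{Betti forms and adelic line bundles}\label{subsec:betti}

Over a simply connected open subset of $S(\C)$, a basis of the period lattice gives $\R$-linear isomorphisms $\Omega_s \colon \R^{2g} \to \Lie A_s$.
The \textit{Betti coordinate} of $\exp(\Omega_s b) \in A_s$ is $b$, which is defined modulo $\Z^{2g}$.
The map $\nabla = \Omega_s \circ db$ does not depend on the basis.
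It is a $\C$-linear projection from each tangent space of $\cA$ onto $\Lie A_s$, and it is compatible with addition and with the action of $R$.
The \textit{Betti form} is the semipositive $(1,1)$-form on $\cA(\C)$ whose Hermitian form is $\xi \mapsto \lvert \nabla \xi \rvert^2$, where the norm on $\Lie A_s$ is given by the Riemann form of $L$.
See \cite[\S2]{DGH21}.
We do not distinguish between real $(1,1)$-forms and Hermitian forms.

By \cite[\S\S6.1--6.2]{YZ}, the bundle $L$ extends to a nef adelic line bundle $\overline{L}$ on $\cA$, whose height function is $\hh$ and whose Chern form is the Betti form.
The bundle $\mathcal{O}(1)$ on projective space with the Fubini--Study metric is also nef, and its height function is $h + O(1)$.
Nefness is preserved by pullbacks and sums.

\begin{prop}\label{prop:YZ}
Let $X$ be a smooth, geometrically irreducible, quasi-projective variety of dimension $e$ over $K$.
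Let $\overline{N}, \overline{M}$ be nef adelic $\Q$-line bundles on $X$ with smooth Chern forms $\nu, \mu$ on $X(\C)$.
Then the integrals of $\nu^i \wedge \mu^{e-i}$ over $X(\C)$ are finite.
If $c \in \Q_{>0}$ satisfies
\[ \int_{X(\C)} \nu^e > e c \int_{X(\C)} \nu^{e-1} \wedge \mu, \]
then $h_{\overline{N}} - c h_{\overline{M}}$ is bounded below on the algebraic points of a non-empty Zariski-open subset of $X$.
\end{prop}

\begin{proof}
The integrals are the geometric intersection numbers of the two bundles \cite{Guo23}; see also \cite[\S5.4]{YZ}.
By Siu's inequality in the form \cite[Theorem~5.2.2]{YZ}, the geometric part of $\overline{N} - c \overline{M}$ is big.
The conclusion is then the height inequality of \cite[\S5.3]{YZ}.
\end{proof}

\section{Non-uniform independence}\label{sec:nonunif}

Fix a family.
In this section we prove the following bound, in which the height of $s$ occurs with an arbitrarily small exponent.

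\begin{thm}\label{thm:nonunif}
Let $n \in \Z_{>0}$ and $\kappa > 0$.
There is a constant $c$, depending only on $n$, $\kappa$ and the family, with the following property.
Let $k \supset K$ be a number field and $s \in S(k)$.
Let $(x_1,P_1), \ldots, (x_n,P_n) \in V_s(\alg)$, where the $x_i$ are singular moduli of discriminants $\Delta_i$, no two of them $c$-linked.
Suppose that $P_1, \ldots, P_n$ are dependent modulo $A_s(k)$ and that no proper subtuple is.
Then
\[ [k(x_1, \ldots, x_n) : k] \leq c \, T^\kappa, \quad \mbox{where } T = [k : \Q] \, (1 + h(s)) \max_{i} \lvert \Delta_i \rvert. \]
\end{thm}

\subsection{Functional relations}

Let $\tau_1(t), \ldots, \tau_r(t)$ be non-constant algebraic functions, holomorphic near $t_0 \in \C$ and with values in $\HH$, where $r \geq 1$.
Let $\rho_i$ be a non-zero algebraic function which is holomorphic near $j(\tau_i(t_0))$.
Put
\begin{equation}\label{eq:Fi}
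F_i(t) = \rho_i(j(\tau_i(t))) \, \frac{d}{dt} j(\tau_i(t)).
\end{equation}
None of the $F_i$ is identically zero.
Call two indices $i, i'$ \textit{equivalent} if $\tau_i = \gamma \tau_{i'}$ for some $\gamma \in \mathrm{GL}_2^+(\Q)$.

\begin{lem}\label{lem:classes}
If $F_1 + \ldots + F_r$ is algebraic over $\C(t)$, then $\sum_{i \in J} F_i = 0$ for every equivalence class $J$.
\end{lem}

\begin{proof}
For each class $J$, let $\tau_J$ be one of the $\tau_i$ with $i \in J$.
Let $\mathcal{K}$ be the field generated over $\C(t)$ by all the $j(\tau_J)$.
If $i \in J$, then $\Phi_N(j(\tau_i), j(\tau_J)) = 0$ for some $N$.
Differentiating this equation shows that $F_i / j'(\tau_J)$ is algebraic over $\mathcal{K}$.
Hence $\sum_{i \in J} F_i = u_J \, j'(\tau_J)$ with $u_J$ algebraic over $\mathcal{K}$.
The functions $j'(\tau_J)$ are algebraically independent over $\mathcal{K}$ by Proposition~\ref{prop:AL}, whereas $\sum_J u_J \, j'(\tau_J)$ is algebraic over $\mathcal{K}$.
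So every $u_J$ vanishes.
\end{proof}

From now on, \textit{definable} means definable in the o-minimal structure $\R_{\mathrm{an},\exp}$.
The restrictions of $j$ and $j'$ to $\F$ are definable.

\begin{prop}\label{prop:level}
Let $n, D \in \Z_{>0}$.
There is a constant $N_0 = N_0(n,D)$ with the following property.
Suppose that $r \leq n$, that each $\rho_i$ satisfies a non-zero polynomial equation $G_i(x, \rho_i(x)) = 0$ of degree at most $D$, and that $F_1 + \ldots + F_r$ is algebraic over $\C(t)$.
Then $\Phi_N(j(\tau_i), j(\tau_{i'}))$ vanishes identically for some $i \neq i'$ and some $N \leq N_0$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:classes}, we may discard indices and assume that all indices are equivalent, that $\sum F_i = 0$, and that no non-empty proper subsum vanishes.
Then $r \geq 2$.
We move $t_0$ slightly and replace each $\tau_i$ by an $\mathrm{SL}_2(\Z)$-translate, which does not change $F_i$.
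In this way we may assume that every $\tau_i(t_0)$ is interior to $\F$ and that $\tau = \tau_1$ is a local coordinate at $t_0$.
Write $\tau_i = \gamma_i \tau$ with $\gamma_i \in \mathrm{SL}_2(\R)$ and $\gamma_1 = 1$.
Then
\begin{equation}\label{eq:funct}
\sum_{i=1}^r \rho_i(j(\gamma_i \tau)) \, (j \circ \gamma_i)'(\tau) = 0
\end{equation}
on a disc $W$ such that every $\gamma_i W$ is interior to $\F$.

Let $\Gamma_r$ be the set of all $(\gamma_2, \ldots, \gamma_r) \in \mathrm{SL}_2(\R)^{r-1}$ for which an identity \eqref{eq:funct} holds, with no non-empty proper subsum vanishing identically, for some such disc $W$ and some algebraic functions $\rho_i$ with equations of degree at most $D$.
This set is definable.
Indeed, we may take $G_i$ irreducible and pass to a smaller disc in $W$.
There are then discs $W_i \subset \C$ such that, for all $\tau \in W$, the number $\rho_i(j(\gamma_i \tau))$ is the only root of $G_i(j(\gamma_i \tau), Y)$ in $W_i$ and is a simple root.
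Conversely, such data determine holomorphic algebraic functions $\rho_i$.
So we need only quantify over the discs and the coefficients of the $G_i$.

Apply Lemma~\ref{lem:classes} to any element of $\Gamma_r$.
Since no proper subsum vanishes, every $\gamma_i$ is a scalar multiple of a rational matrix.
Thus $\Gamma_r$ is countable and definable, hence finite.
Take for $N_0$ the largest determinant of a primitive integer matrix proportional to a matrix $\gamma_2$ which occurs in one of $\Gamma_2, \ldots, \Gamma_n$, or $N_0 = 1$ if there is none.
\end{proof}

\subsection{Bounding the coefficients}

\begin{lem}\label{lem:small}
In the situation of Theorem~\ref{thm:nonunif}, there are non-zero $\alpha_1, \ldots, \alpha_n \in R$ such that $\sum \alpha_i P_i \in A_s(k)$ and $\lVert \alpha \rVert \leq T^{c_1}$.
Here $c_1$ depends only on $n$ and the family.
\end{lem}

\begin{proof}
Note that $T \geq 3$.
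Let $F$ be the field generated over $k$ by the points $(x_i,P_i)$, and let $f = [F : k]$.
Then $f \ll \prod \cl(\Delta_i) \leq T^n$.
Put
\[ Q_i = f P_i - \mathrm{Tr}_{F/k}(P_i) \in A_s(F). \]
By \eqref{eq:htsing} and \eqref{eq:upper}, we have $\hh(Q_i) \leq 4 f^2 \hh(P_i) \leq T^{O(1)}$.
If $\sum \beta_i P_i \in A_s(k)$ with $\beta \in R^n$, then $\sum \beta_i Q_i = 0$.
So Proposition~\ref{prop:masser} applies to the points $\theta Q_i$, where $\theta$ runs over a $\Z$-basis of $R$.
It gives a non-zero $\beta \in R^n$ with $\sum \beta_i Q_i = 0$ and $\lVert \beta \rVert \leq T^{O(1)}$.
Then $\alpha = f \beta$ satisfies $\sum \alpha_i P_i \in A_s(k)$.
By minimality, no $\alpha_i$ is zero.
\end{proof}

\subsection{Counting conjugates}

We use the following form of the Pila--Wilkie theorem, due to Habegger and Pila.

\begin{prop}[{\cite[Corollary~7.2]{HP16}}]\label{prop:count}
Fix a definable family of subsets of $\R^p \times \R^q$, and let $\kappa > 0$.
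There is a constant $c$ with the following property.
Let $Z$ be a member of the family and $B \geq 1$.
Let $\Sigma \subset Z$ be a set of points $(y,z)$ such that the coordinates of $y$ are algebraic, of degree at most $2$ and multiplicative height at most $B$.
Suppose that $z$ takes more than $c B^\kappa$ values on $\Sigma$.
Then there is a continuous path $(y(t), z(t))$, $0 \leq t \leq 1$, in $Z$ which is real analytic on $(0,1)$ and such that $y(t)$ is semialgebraic, $z(t)$ is non-constant, and $z(0)$ is one of the values of $z$ on $\Sigma$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:nonunif}]
Take $\alpha$ from Lemma~\ref{lem:small}.
Choose a period matrix of $A_s$ in a fixed fundamental set for level $3$, consisting of finitely many translates of Siegel's fundamental domain.
This determines $\Omega_s$.
The ring $R$ acts on the Betti coordinates $\R^{2g}$ by integer matrices.
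Let $v \in [0,1)^{2g}$ be the Betti coordinate of $\sum \alpha_i P_i$.
Consider the set $Z$ of pairs $(y,z) = ((\tau,u),(\tau,b))$, where $\tau \in \F^n$, $u \in \R^{2g}$ and $b = (b_1, \ldots, b_n) \in [0,1)^{2gn}$ satisfy
\begin{equation}\label{eq:Z}
(j(\tau_i), \exp(\Omega_s b_i)) \in V_s \mbox{ for all } i, \qquad \sum_{i=1}^n \alpha_i b_i = v + u.
\end{equation}
By Peterzil and Starchenko \cite{PS13}, the uniformisation of the universal abelian variety is definable on such a fundamental set.
So $Z$ belongs to a definable family which depends only on $n$ and on the family of correspondences.

For every $\sigma \in \Gal(\alg/k)$, we have $(\sigma x_i, \sigma P_i) \in V_s$ and $\sum \alpha_i \sigma P_i = \sum \alpha_i P_i$.
Thus $\sigma$ gives a point of $Z$ with $j(\tau_i) = \sigma x_i$, in which $u$ is an integer vector of size $O(\lVert \alpha \rVert)$.
The coordinates of $y$ at this point have degree at most $2$ and multiplicative height at most $T^{c_2}$, with $c_2$ depending only on $n$ and the family.
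These points give at least $[k(x_1, \ldots, x_n) : k]$ values of $z$.

Suppose that this degree exceeds $c T^\kappa$, with $c$ large.
Proposition~\ref{prop:count}, with exponent $\kappa / c_2$, gives a path $(\tau(t), u(t), b(t))$ satisfying \eqref{eq:Z}, such that $j(\tau_i(0)) = \sigma x_i$ for all $i$ and some $\sigma$.
Each value of $\tau_i$ allows only finitely many values of $b_i$.
So $b_i(t)$ is constant whenever $\tau_i(t)$ is, and the set $I$ of indices for which $\tau_i(t)$ is non-constant is not empty.

Choose $t_0 \in (0,1)$ such that $V_s \to \A^1$ is \'etale above $j(\tau_i(t_0))$ for all $i \in I$.
The functions $\tau_i(t)$ and $u(t)$ extend to holomorphic algebraic functions on a complex neighbourhood of $t_0$.
For $i \in I$ and real $t$ near $t_0$, we have $\Omega_s b_i(t) = \zeta_i(j(\tau_i(t)))$, where $\zeta_i$ is a holomorphic logarithm of a local branch of $V_s$.

Let $\ell$ be a non-zero linear form on $\Lie A_s$, and let $\omega \neq 0$ be the corresponding regular differential on the smooth projective model of $V_s$.
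Then $\rho_i = \alpha_i (\ell \circ \zeta_i)'$ is a branch of the non-zero algebraic function $\alpha_i \omega / dx$.
The genus of this model and the degree of $x$ on it are bounded in the family, and hence so is the degree of $\omega / dx$.
Therefore $\rho_i$ satisfies an equation whose degree is at most a constant $D$ depending only on the family.

Apply $\ell \circ \Omega_s$ to the last equation in \eqref{eq:Z} and differentiate.
In the notation \eqref{eq:Fi}, we obtain
\[ \sum_{i \in I} F_i(t) = \ell(\Omega_s u'(t)) \]
for real $t$ near $t_0$.
The right-hand side is a linear combination of the coordinates of $u'(t)$ with constant coefficients.
So, by the identity theorem, $\sum_{i \in I} F_i$ is algebraic over $\C(t)$.
Proposition~\ref{prop:level} now gives $i \neq i'$ and $N \leq N_0(n,D)$ such that $\Phi_N(j(\tau_i(t)), j(\tau_{i'}(t))) = 0$ near $t_0$.
This equation holds on $(0,1)$ by analyticity, and at $t = 0$ by continuity.
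Hence $\Phi_N(x_i, x_{i'}) = 0$, which is excluded if $c \geq N_0(n,D)$.
\end{proof}

\section{Uniform independence}\label{sec:unif}

We continue to work with a fixed family.
The next result removes the height from Theorem~\ref{thm:nonunif}.
It assumes nothing about the size of the coefficients of the relation.

\begin{thm}\label{thm:height}
Let $n \in \Z_{>0}$.
There is a constant $c$, depending only on $n$ and the family, with the following property.
Let $k \supset K$ be a number field and $s \in S(k)$.
Let $(x_1,P_1), \ldots, (x_n,P_n) \in V_s(\alg)$, where the $x_i$ are singular moduli with $[k(x_i) : k] \geq c$, no two of them $c$-linked.
If $P_1, \ldots, P_n$ are dependent modulo $A_s(k)$, then
\[ h(s) \leq c \Bigl( 1 + \max_{1 \leq i \leq n} h(x_i) \Bigr). \]
\end{thm}

\subsection{Generic conjugates}

We first show that Galois conjugates of singular moduli escape every hypersurface of bounded degree, whatever its field of definition.
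The proof uses the familiar passage from finiteness to uniformity by means of a determinant; compare \cite{Sca04}.

\begin{lem}\label{lem:generic}
Let $n, m, D \in \Z_{>0}$.
There is a constant $c = c(n,m,D)$ with the following property.
Let $k$ be a number field, and let $x_1, \ldots, x_n$ be singular moduli with $[k(x_i) : k] \geq c$, no two of them $c$-linked.
Let $G$ be a non-zero complex polynomial of degree at most $D$ in $n(m+1)$ variables.
Then there are $\sigma_0, \ldots, \sigma_m \in \Gal(\alg/k)$ such that
\[ G\bigl( (\sigma_l x_i)_{1 \leq i \leq n, \, 0 \leq l \leq m} \bigr) \neq 0. \]
\end{lem}

\begin{proof}
Let $M_1, \ldots, M_r$ be the monomials of degree at most $D$ in $n(m+1)$ variables.
Let $X^{(1)}, \ldots, X^{(r)}$ be independent tuples of such variables.
Then $G_0 = \det(M_p(X^{(q)}))_{p,q}$ is a non-zero polynomial which depends only on $n, m, D$.
Let $c_0 \geq 1$ be the constant attached to it by Proposition~\ref{prop:AO}.
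We take $c > c_0$, so that the discriminant of each $x_i$ exceeds $c_0$ in absolute value.

We choose $r(m+1)$ elements $\sigma$ of $\Gal(\alg/k)$ in turn, so that no two of the $nr(m+1)$ numbers $\sigma x_i$ are $c_0$-linked.
For two numbers with the same $\sigma$, this holds by hypothesis.
At each step, at most $nr(m+1) c_0^3$ numbers are $c_0$-linked to one already chosen, because $\Phi_N$ has degree at most $N^2$ in each variable.
The set of $\sigma$ which send some $x_i$ to one of these has Haar measure at most $n^2 r (m+1) c_0^3 / c$.
This is less than $1$ for large $c$, so the choice is possible.

Arrange the chosen elements into $r$ tuples $(\sigma_0, \ldots, \sigma_m)$.
They give $r$ points of $\A^{n(m+1)}$ at which the determinant $G_0$ is non-zero.
So no non-zero polynomial of degree at most $D$ vanishes at all $r$ points.
\end{proof}

\subsection{Rigidity}

Suppose that $\dim S \geq 1$, and put $m = 2 \dim S$.
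The map $\cV \to S \times \A^1$ is generically \'etale.
Choose a small ball $U \subset S(\C)$, a disc $W \subset \C$ such that this map is \'etale over $U \times W$, and a holomorphic branch $(s,x) \mapsto P(s,x) \in A_s$ of $\cV$ over $U \times W$.
Let $b(s,x) \in \R^{2g}$ be a continuous choice of its Betti coordinate.
Fix $w_0 \in W$, and define $f_x \colon U \to \R^{2g}$ for $x \in W$ by
\[ f_x(s) = b(s,x) - b(s,w_0). \]

\begin{lem}\label{lem:rigid}
There are $s_0 \in U$ and $w_1, \ldots, w_m \in W$ such that the map $(f_{w_1}, \ldots, f_{w_m})$ has injective differential at $s_0$.
\end{lem}

\begin{proof}
Since $U$ has real dimension $m$, it suffices to find a point at which the differentials of the coordinates of all the $f_x$ span the real cotangent space.
Suppose that the largest dimension of this span is $p < m$.
Choose $p$ of these coordinate functions with independent differentials at some point.
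Near that point, their differentials remain independent and span all the others.
Their common level set therefore contains a non-constant smooth arc $s(t)$ along which every $f_x$ is constant.

Put $z_t(x) = \Omega_{s(t)} f_x(s(t))$.
This is a logarithm of $P(s(t),x) - P(s(t),w_0)$, so it is holomorphic in $x$.
The $\R$-linear isomorphism $\Psi_t = \Omega_{s(t)} \Omega_{s(0)}^{-1}$ satisfies $z_t = \Psi_t z_0$.
Write $\Psi_t = \Psi' + \Psi''$ with $\Psi'$ complex linear and $\Psi''$ antilinear.
Then $\Psi'' z_0 = z_t - \Psi' z_0$ is both holomorphic and antiholomorphic in $x$, and it vanishes at $w_0$.
So it is zero.
The vectors $z_0(x)$ span $\Lie A_{s(0)}$ over $\C$, because no non-zero invariant $1$-form vanishes on $V_{s(0)}$.
Hence $\Psi'' = 0$.

The map $\Psi_t$ respects the period lattices and their symplectic forms.
It therefore induces an isomorphism of polarised abelian varieties $A_{s(0)} \to A_{s(t)}$.
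Up to a translation, this isomorphism carries a branch of $V_{s(0)}$ to a branch of $V_{s(t)}$.
Both curves are irreducible, so $(A_{s(t)}, V_{s(t)})$ is isomorphic to $(A_{s(0)}, V_{s(0)} - Q)$ for some $Q \in A_{s(0)}$.
Since $(0,0) \in V_{s(t)}$, we have $(0,Q) \in V_{s(0)}$, which leaves finitely many possibilities for $Q$.
By condition (2) of Definition~\ref{def:family}, the arc $s(t)$ takes only finitely many values.
This is a contradiction.
\end{proof}

\subsection{A height inequality}

Let $X$ be the fibre product over $S$ of $n(m+1)$ copies of $\cV$.
It is geometrically integral, because it is flat over $S$ with geometrically integral fibres.
It is finite and surjective over $S \times \A^{n(m+1)}$.
Write its points as
\[ \bigl( s, (x_{i,l}, P_{i,l})_{1 \leq i \leq n, \, 0 \leq l \leq m} \bigr). \]
For $1 \leq l \leq m$, let $Q_{i,l} \colon X \to \cA$ be the morphism $P_{i,l} - P_{i,0}$.

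\begin{prop}\label{prop:ineq}
There are a non-empty Zariski-open subset $X^\circ \subset X$ and a constant $c$ with the following property.
Suppose that a point of $X^\circ(\alg)$ satisfies
\begin{equation}\label{eq:rel}
\sum_{i=1}^n \alpha_i Q_{i,l} = 0 \quad \mbox{for } 1 \leq l \leq m,
\end{equation}
for some non-zero $\alpha \in R^n$.
Then $h(s) \leq c \bigl( 1 + \sum_{i,l} h(x_{i,l}) \bigr)$ at this point.
\end{prop}

\begin{proof}
We work on the smooth locus of $X$, and put $e = \dim X$.
Let $\overline{H}$ be the sum of the pullbacks of the Fubini--Study bundle under the maps $x_{i,l}$, and let $\omega_H$ be its Chern form.
Let $\overline{H}_S$ be the pullback of the Fubini--Study bundle from $S$.
For non-zero $\beta \in R^n$, the number $\lVert \beta \rVert^2$ is an integer.
Define nef adelic $\Q$-line bundles
\[ \overline{M} = \overline{H} + \overline{H}_S + \sum_{i,l} Q_{i,l}^* \overline{L}, \qquad
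\overline{N}_\beta = \overline{H} + \frac{1}{\lVert \beta \rVert^2} \sum_{l=1}^m \Bigl( \sum_{i=1}^n \beta_i Q_{i,l} \Bigr)^{\!*} \, \overline{L}. \]
Let $\mu$ be the Chern form of $\overline{M}$.

The algebra $R \otimes \R$ is either $\R$ or $\C$.
Let $\mathbb{S}$ be the compact set of $a \in (R \otimes \R)^n$ with $\lVert a \rVert = 1$.
For $a \in \mathbb{S}$, define a semipositive form by
\[ \nu_a(\xi) = \omega_H(\xi) + \sum_{l=1}^m \Bigl\lvert \sum_{i=1}^n a_i \nabla dQ_{i,l}(\xi) \Bigr\rvert^2. \]
By Section~\ref{subsec:betti}, the Chern form of $\overline{N}_\beta$ is $\nu_{\beta / \lVert \beta \rVert}$.
The Cauchy--Schwarz inequality gives $\nu_a \leq n \mu$, and so
\begin{equation}\label{eq:mixed}
\int \nu_a^{e-1} \wedge \mu \leq n^{e-1} \int \mu^e < \infty.
\end{equation}

We claim that each $\nu_a$ is positive definite somewhere.
By symmetry, assume that $a_1 \neq 0$.
The branch $P(s,x)$ identifies $U \times W^{n(m+1)}$ with an open subset of $X(\C)$.
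With the notation of Lemma~\ref{lem:rigid}, consider the point where $s = s_0$, where $x_{1,l} = w_l$ for all $l$, and where $x_{i,l} = w_0$ for all $i \geq 2$.
Let $\xi$ be a tangent vector there with $\nu_a(\xi) = 0$.
Since $\omega_H(\xi) = 0$, the vector $\xi$ is tangent to the factor $U$.
Along that factor, $Q_{i,l}$ is the zero section for $i \geq 2$, while $Q_{1,l}$ has Betti coordinate $f_{w_l}$.
Hence $df_{w_l}(\xi) = 0$ for every $l$, and so $\xi = 0$.
This proves the claim.

The function $a \mapsto \int \nu_a^e$ is therefore positive on $\mathbb{S}$.
It is lower semicontinuous by Fatou's lemma, so it has a positive minimum.
Together with \eqref{eq:mixed}, this gives a single $c_0 \in \Q_{>0}$ for which Proposition~\ref{prop:YZ} applies to every pair $(\overline{N}_\beta, \overline{M})$.
Thus, for each non-zero $\beta \in R^n$, there are a non-empty open subset $X_\beta \subset X$ and a constant $c_\beta$ such that
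\begin{equation}\label{eq:beta}
c_0 \Bigl( h(s) + \sum_{i,l} \hh(Q_{i,l}) \Bigr) \leq \frac{1}{\lVert \beta \rVert^2} \sum_{l} \hh \Bigl( \sum_i \beta_i Q_{i,l} \Bigr) + \sum_{i,l} h(x_{i,l}) + c_\beta
\end{equation}
on $X_\beta(\alg)$.

Put $\eta = (c_0/n)^{1/2}$.
The vectors $\beta / \lVert \beta \rVert$ are dense in $\mathbb{S}$.
So there is a finite set $\mathcal{B} \subset R^n \setminus \{0\}$ such that every $a \in \mathbb{S}$ is within $\eta$ of $\beta / \lVert \beta \rVert$ for some $\beta \in \mathcal{B}$.
Let $X^\circ = \bigcap_{\beta \in \mathcal{B}} X_\beta$.

Consider a point of $X^\circ(\alg)$ which satisfies \eqref{eq:rel}, and choose such a $\beta$ for $a = \alpha / \lVert \alpha \rVert$.
The function $\hh^{1/2}$ is a norm on the vector space $A_s(\alg) \otimes \R$ over $R \otimes \R$.
Hence \eqref{eq:rel} gives, for each $l$,
\[ \frac{1}{\lVert \beta \rVert^2} \hh \Bigl( \sum_i \beta_i Q_{i,l} \Bigr)
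= \hh \Bigl( \sum_i \Bigl( \frac{\beta_i}{\lVert \beta \rVert} - \frac{\alpha_i}{\lVert \alpha \rVert} \Bigr) Q_{i,l} \Bigr)
\leq n \eta^2 \sum_i \hh(Q_{i,l}). \]
Since $n \eta^2 = c_0$, the N\'eron--Tate terms in \eqref{eq:beta} cancel.
We are left with
\[ c_0 h(s) \leq \sum_{i,l} h(x_{i,l}) + \max_{\beta \in \mathcal{B}} c_\beta. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
We use induction on $\dim S$, the case $\dim S = 0$ being trivial.
Take $X^\circ$ from Proposition~\ref{prop:ineq}.
The image of $X \setminus X^\circ$ under the finite map to $S \times \A^{n(m+1)}$ is a proper closed subset.
So there are a non-empty open subset $S^\circ \subset S$ and an integer $D$ such that, for each $s \in S^\circ(\alg)$, the fibre of this image at $s$ lies in a hypersurface $G_s = 0$ of degree at most $D$.

Over a finite extension $K'$ of $K$, the complement of $S^\circ$ is a finite union of bases of families of smaller dimension.
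Replacing $k$ by $kK'$ preserves the dependence of the $P_i$, and it divides each $[k(x_i) : k]$ by at most $[K' : K]$.
The induction hypothesis therefore covers $s \notin S^\circ$.

Suppose that $s \in S^\circ$.
If $c$ is large, then Lemma~\ref{lem:generic} gives $\sigma_0, \ldots, \sigma_m \in \Gal(\alg/k)$ with $G_s((\sigma_l x_i)) \neq 0$.
The $\sigma_l$ fix $s$, so
\[ \bigl( s, (\sigma_l x_i, \sigma_l P_i)_{i,l} \bigr) \in X^\circ(\alg). \]
Choose a non-zero $\alpha \in R^n$ with $\sum \alpha_i P_i \in A_s(k)$.
Then $\sum_i \alpha_i (\sigma_l P_i - \sigma_0 P_i) = 0$ for every $l$, which is \eqref{eq:rel}.
Since $h(\sigma_l x_i) = h(x_i)$, Proposition~\ref{prop:ineq} gives the result.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C \geq 1$ be large, and suppose that $\sum \alpha_i P_i \in A(k)$ for some non-zero $\alpha \in \Z^n$.
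Implied constants below depend only on $n$, $\delta$ and $\epsilon$.

Lemma~\ref{lem:reduce} gives a field $k'$ with $[k' : \Q] \ll d$, a point $s \in S(k')$ in one of finitely many families, and points $(x_i, P_i') \in V_s(\alg)$ such that the $P_i'$ are dependent modulo $A_s(k')$.
Discarding indices, we may assume that no proper subtuple is dependent.
Let $\Delta$ be the largest of the remaining $\lvert \Delta_i \rvert$.

Define $\eta > 0$ by
\[ 2 \eta = \frac{1}{2} - \frac{1}{2+\epsilon}. \]
By hypothesis, $d \leq \lvert \Delta_i \rvert^{1/(2+\epsilon)}$.
So \eqref{eq:siegel} gives, for every $i$,
\begin{equation}\label{eq:orbit}
[k'(x_i) : k'] \geq \frac{\cl(\Delta_i)}{[k' : \Q]} \gg \lvert \Delta_i \rvert^{\eta} \geq C^\eta.
\end{equation}
For large $C$, we may therefore apply Theorem~\ref{thm:height}.
With \eqref{eq:htsing}, it yields $h(s) \ll \Delta^{1/2}$.
Hence
\[ T = [k' : \Q] \, (1 + h(s)) \, \Delta \ll \Delta^2. \]
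Theorem~\ref{thm:nonunif} with $\kappa = \eta/4$, combined with \eqref{eq:orbit}, now gives
\[ \Delta^{\eta} \ll T^{\eta/4} \ll \Delta^{\eta/2}. \]
Thus $\Delta \ll 1$.
Since $\Delta \geq C$, this is impossible once $C$ is large enough in terms of $n$, $\delta$ and $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:end}]
If $E$ does not have complex multiplication, then apply Theorem~\ref{thm:main} with $\epsilon = 1$.
Otherwise $j(E)$ is a singular modulus of degree at most $d$, so \eqref{eq:siegel} leaves finitely many possibilities for $E$ over $\alg$.
For each of them, the last assertion of Lemma~\ref{lem:reduce} supplies finitely many families with $R = \End(E_{\alg})$.
Theorems~\ref{thm:nonunif} and \ref{thm:height} hold for these families.
The preceding proof, with $\epsilon = 1$, then applies to coefficients $\alpha \in R^n$, with constants which depend also on $d$.
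\end{proof}

\end{document}
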